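\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,enumerate,hyperref}
\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\R}{\mathbb R}
\newcommand{\CC}{\mathbb C}
\newcommand{\Z}{\mathbb Z}
\newcommand{\E}{\mathbb E}
\renewcommand{\P}{\mathbb P}
\newcommand{\A}{\mathcal A}
\newcommand{\D}{\mathcal D}
\newcommand{\T}{\mathcal T}
\newcommand{\M}{\mathcal M}
\newcommand{\En}{\mathcal E}
\newcommand{\var}{\operatorname{Var}}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}
\newcommand{\hg}{\hat\gamma}
\newcommand{\eps}{\epsilon}

\begin{document}
\title{Liouville first passage percolation: the weight exponent to second order at high temperatures}
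\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Give each vertex $v$ of a planar box of side $N$ the weight $e^{\gamma\eta_{N,v}}$, where $\eta_N$ is the discrete Gaussian free field. We show that for small $\gamma$ the largest expected distance between two vertices is $N^{\chi(\gamma)+o(1)}$, where
$\chi(\gamma)=1-a^*(2\gamma)^{4/3}+\frac2\pi\gamma^2+O(\gamma^{7/3-\eps})$ for every $\eps>0$. Here $a^*$ is the constant of Otto and Palmieri for curves in a Brownian potential. Equivalently, the dimension of Liouville quantum gravity with parameter $\hg$ is $2+(2\pi^2)^{1/3}a^*\hg^{4/3}+O(\hg^{7/3-\eps})$. In particular it has no term of order $\hg^2$.
\end{abstract}

\section{Introduction}

We study the growth exponent of Liouville first passage percolation (Liouville FPP) at small inverse temperature. Let $V_N=\{0,\dots,N\}^2$. The discrete Gaussian free field (GFF) $\{\eta_{N,v}\}_{v\in V_N}$ is the centered Gaussian process whose covariance is the Green's function of simple random walk killed on $\partial V_N$. For $\gamma>0$ put
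$$D_{N,\gamma}(x,y)=\min_\pi\sum_{v\in\pi}e^{\gamma\eta_{N,v}},$$
the minimum being over nearest-neighbor paths from $x$ to $y$ in $V_N$.

Our answer involves one constant. Let $\mathcal W$ be a planar white noise and let
$$A_n=\max_f\Big\{\int_0^1\!\!\int_0^{f(x)}\mathcal W(dy\,dx)-\frac12\int_0^1f'(x)^2dx\Big\},$$
where $f$ is continuous, vanishes at $0$ and $1$, and is linear on each dyadic interval of length $2^{-n}$. By Otto and Palmieri \cite[Theorem 1]{OP}, the limit
\begin{equation}\label{eq:astar}
a^*=\lim_{n\to\infty}\frac{\E A_n}{n\log2}
\end{equation}
exists and lies in $(0,\infty)$.

\begin{theorem}\label{thm:main}
There is $\gamma_0>0$ such that for every $0<\gamma\le\gamma_0$,
$$\max_{x,y\in V_N}\E D_{N,\gamma}(x,y)=N^{\chi(\gamma)+o(1)}\qquad\text{as }N\to\infty,$$
and for every $\eps>0$ the exponent satisfies
$$\chi(\gamma)=1-a^*(2\gamma)^{4/3}+\frac2\pi\gamma^2+O_\eps(\gamma^{7/3-\eps}).$$
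\end{theorem}

We deduce this from a statement about Liouville quantum gravity (LQG). For $\hg\in(0,2)$ let $d_{\hg}$ be the dimension of $\hg$-LQG \cite{DGw}, and set
$$\xi=\hg/d_{\hg},\qquad Q=2/\hg+\hg/2,\qquad\lambda=\lambda(\xi)=1-\xi Q.$$
The map $\hg\mapsto\xi$ is continuous and increasing \cite{DGw}, so it attains all small positive values. We will see that $\chi(\gamma)=1-\lambda(\sqrt{2/\pi}\,\gamma)$.

\begin{theorem}\label{thm:lambda}
For every $\eps>0$, as $\xi\to0$ and $\hg\to0$,
\begin{align}
\lambda(\xi)&=(2\pi)^{2/3}a^*\xi^{4/3}-\xi^2+O_\eps(\xi^{7/3-\eps}),\label{eq:lambda}\\
d_{\hg}&=2+(2\pi^2)^{1/3}a^*\hg^{4/3}+O_\eps(\hg^{7/3-\eps}).\label{eq:dim}
\end{align}
\end{theorem}

\begin{remark}
We expect that the remainder in \eqref{eq:lambda} is really $\xi^{8/3+o(1)}$, but we do not prove this. The main obstruction in our argument is the error in \eqref{eq:J}. We also have no closed form for $a^*$.
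\end{remark}

\subsection{Background and related works}

Ding and Goswami \cite{DG16} proved that $\max_{x,y}\E D_{N,\gamma}(x,y)\le C_\gamma N^{1-\gamma^2/10^3}$ for small $\gamma$. In \cite{DG19} they improved the exponent to $1-c\gamma^{4/3}/\log(1/\gamma)$, which contradicts the prediction of Watabiki \cite{Wat}. Ding and Gwynne \cite{DGw} and Ang \cite{Ang} related the continuum and discrete exponents to $d_{\hg}$. Their work also gives $2+\hg^2/2\le d_{\hg}\le2+\hg^2/2+\sqrt2\hg$, that is,
\begin{equation}\label{eq:apriori}
0\le\lambda\le\sqrt2\,\xi.
\end{equation}
Further bounds are due to Gwynne and Pfeffer \cite{GP} and, very recently, to Cardoso-Perell\'o and Contreras-Hip \cite{CC}. For small $\xi$ these works place $\lambda$ between $c\xi^{4/3}/\log(1/\xi)$ and $\sqrt2\xi$. Theorem~\ref{thm:lambda} determines its first two terms.

The power $4/3$ is related to the power $3/4$ in the matching theorem of Leighton and Shor \cite{LS}, and it appears in the work of Ding and Wirth \cite{DW} on the random field Ising model. Curves in a Brownian potential were studied in \cite{DEP,OPW,OP}, and a limit of the form \eqref{eq:astar} was first obtained by Otto, Palmieri and Wagner \cite{OPW}. The idea of reducing an isotropic problem to $A_n$ by geometric linearization is explained in \cite[Section 2]{OP}, for an isoperimetric problem and to leading order.

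We use the LQG metric of \cite{DDDF,DFGPS,GM} through a few of its basic properties. Gaussian concentration for logarithms of distances is a standard tool there, see \cite{DDDF}. The description of the gradient of a distance by its geodesic is developed in \cite{Cai}. The shift in Subsection~\ref{sub:shift} is a version of the statistical tilt symmetry of \cite{SVBO}. Discarding intervals that touch a much coarser dyadic point is a device borrowed from \cite{NTV}.

\subsection{New challenges at second order}

A natural approach is to divide the scales into blocks of $n$ and to treat the geodesic as a graph within each block. Separating two blocks costs about $\xi^{4/3}$. Slopes within a block reach $\xi^{2/3}\sqrt n$, so replacing length by Dirichlet energy costs about $\xi^{8/3}n^2$. The error per scale is then $\xi^{4/3}/n+\xi^{8/3}n\ge\xi^2$. Thus no choice of $n$ reveals the second term of \eqref{eq:lambda}.

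We therefore never treat the geodesic as a graph. We describe it by angles, each measured relative to the preceding scale, so that the errors do not accumulate. The price is that the covariance of the field along two curves is known only up to an error which is not small compared with the area between them. The Sudakov--Fernique inequality does not directly tolerate such an error, and Lemma~\ref{lem:stability} is designed to absorb it. We also need concentration of the LQG metric at the scale $\xi^{4/3}$ as $\xi\to0$, which we prove by a bootstrap.

\subsection{A heuristic outline of proof}

Cut a geodesic where it meets the perpendicular bisector of its endpoints, and repeat in both halves. After $n$ rounds we have a polygon described by angles $\alpha=(\alpha_I)$, one for each dyadic interval $I$. At each cut we use
$$\log(D_-+D_+)=\log2+\tfrac12(\log D_-+\log D_+)+\log\cosh\big(\tfrac12\log(D_-/D_+)\big).$$
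The last term averages to $\frac12\xi^2\log2$ along any reasonable polygon. The other terms telescope, and we obtain
$$n\big(\lambda+\tfrac12\xi^2\big)\log2\approx\E\max_\alpha\Big\{\xi X(\alpha)-\tfrac12\sum_I|I|\alpha_I^2\Big\},$$
where $X(\alpha)$ is the average of the GFF over the polygon.

To first order, the variance of an increment of $X$ is $2\pi$ times an area, as for white noise. This produces $(2\pi)^{2/3}a^*\xi^{4/3}$. The next correction is minus a quadratic form. Hence white noise is close to $X$ plus an independent \emph{linear} function of $\alpha$. A linear function can be removed by completing the square, which yields a second contribution of $\frac12\xi^2n\log2$. The two contributions add up to the term $-\xi^2$ in \eqref{eq:lambda}.

\subsection{Notation convention}

Fix $\eps\in(0,1/100)$. We always take $\xi$ small in terms of $\eps$. Constants $C,c$, and those in $O(\cdot)$, may depend on $\eps$ and on numbers declared to be fixed, but not on $\xi$. Let $n$ be \emph{any} integer in $[1/(2\xi),2/\xi]$ and put
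$$L=\log(1/\xi),\quad\theta=n^\eps\xi^{2/3},\quad\vartheta=\theta L,\quad k=\lceil20\log_2n\rceil,\quad l=\lceil\log_2(1/\theta)\rceil.$$
Thus $k$ and $l$ are of order $L$, and $n\theta^2\to0$. From now on $x\approx y$ means $x-y=O(\xi^{4/3-3\eps})$.

An event holds \emph{with overwhelming probability} (w.o.p.) if it fails with probability $O(\xi^p)$ for every fixed $p$. We write $U\prec\omega$ if $|U|\le\xi^{-\eps'}\omega$ w.o.p.\ for every fixed $\eps'>0$. For a family of such bounds, \emph{uniformly} means that they hold simultaneously w.o.p. We put $F[x,y]=(F(x)-F(y))/(x-y)$. For a centered Gaussian process $R$ we put $d_R^2(\alpha,\beta)=\E(R(\alpha)-R(\beta))^2$, and we always use continuous versions.

\section{Preliminaries}

\subsection{A family of dyadic polygons}

To \emph{split} a segment $[z,w]\subset\CC$ \emph{with angle} $\phi\in(-\pi/2,\pi/2)$ is to replace it by $[z,m]$ and $[m,w]$, where $m=\frac12(z+w)+\frac i2(w-z)\tan\phi$. Every point of the perpendicular bisector arises in this way. Both new segments have length $\frac12|z-w|\sec\phi$.

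Let $\D_j$ be the set of half-open dyadic intervals of length $2^{-j}$ in $[0,1)$, and let $\T_n=\bigcup_{j<n}\D_j$. Denote the left and right halves of $I$ by $I_-$ and $I_+$, and let $H_I=\mathbf 1_{I_-}-\mathbf 1_{I_+}$. For $\alpha=(\alpha_I)_{I\in\T_n}$ and $x\in\R$ define
$$f_\alpha(x)=\int_0^x\sum_I\alpha_IH_I,\qquad P_\alpha(x)=\int_0^x\prod_I(1+iH_I\tan\alpha_I),\qquad\|\alpha\|^2=\sum_I|I|\alpha_I^2=\int(f_\alpha')^2.$$
The $f_\alpha$ are exactly the functions in the definition of $A_n$. For $|\alpha_I|<\pi/2$, the map $P_\alpha$ traces on $[0,1]$ a polygon from $0$ to $1$, and it is the identity elsewhere. The \emph{side} $S_I$ is the segment joining the images of the endpoints of $I$. Splitting $S_I$ with angle $\alpha_I$ gives $S_{I_-}$ and $S_{I_+}$.

Call $I\in\D_j$ \emph{frozen} if $j\ge k$ and $I$ has an endpoint in $2^{k-j}\Z$. The frozen intervals of $\D_j$ have total length at most $2^{1-k}$. At most $2k$ unfrozen intervals share a given endpoint. For $0<t\le4$ let
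$$\A_t=\{\alpha:\ |\alpha_I|\le t\theta\text{ for all }I,\text{ and }\alpha_I=0\text{ for frozen }I\}.$$
For $\alpha\in\A_4$ the length of $S_I$ lies between $|I|$ and $2|I|$. The splittings at level $j$ move the polygon by $O(\theta2^{-j})$, so $|P_\alpha(x)-x|\le C\theta$.

\begin{lemma}\label{lem:chord}
For $\alpha\in\A_4$ and real $x,y$ with $r=|x-y|>0$,
\begin{align*}
f_\alpha[x,y]&=\sum_{I\ni x,\,|I|\ge r}\alpha_IH_I(x)+O(\vartheta),\\
P_\alpha[x,y]&=\exp\Big(if_\alpha[x,y]+\sum_{I\ni x,\,|I|\ge r}\log\sec\alpha_I+O(\vartheta^2)\Big).
\end{align*}
In particular $P_\alpha$ is bi-Lipschitz with constant $2$.
\end{lemma}

\begin{proof}
For a dyadic interval $J\subset\R$ let $\phi_J=\sum_{I\supsetneq J}\alpha_IH_I|_J$ and $\psi_J=\sum_{I\supsetneq J}\log\sec\alpha_I\in[0,1]$. The averages of $f_\alpha'$ and $P_\alpha'$ over $J$ are $\phi_J$ and $e^{i\phi_J+\psi_J}$. Let $J,J'$ be adjacent and of equal length. An interval containing just one of them has their common point as an endpoint. Among intervals containing both, only the smallest can have $H_I|_J\ne H_I|_{J'}$. Hence $|\phi_J-\phi_{J'}|\le C\vartheta$ and $|\psi_J-\psi_{J'}|\le C\vartheta^2$.

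Decompose the interval between $x$ and $y$ into maximal dyadic intervals $J$. There are at most two of each length. The ancestor of $J$ with length in $[r,2r)$ is equal or adjacent to the dyadic interval of that length containing $x$. So, with $m=1+\log(r/|J|)$, the numbers $\phi_J$ and $\psi_J$ differ from the two sums in the statement by $O(m\vartheta)$ and $O(m\vartheta^2)$. Averaging with weights $|J|/r$ gives the first formula. For the second, use $e^{i\phi+\psi}=1+i\phi+O(\phi^2+|\psi|)$ for $|\psi|\le1$, and note that $\phi_J-f_\alpha[x,y]$ has average zero.
\end{proof}

\subsection{Some inequalities for Gaussian processes}

Besides Dudley's entropy bound and the Borell--TIS inequality \cite{AT}, we use three results.
\begin{enumerate}[(G1)]
\item (Sudakov--Fernique, \cite[Theorem 2.2.3]{AT}.) If $R,R'$ are continuous centered Gaussian processes on a compact set with $d_R\le d_{R'}$, then $\E\max(R+F)\le\E\max(R'+F)$ for every deterministic continuous $F$.
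\item (Maurey--Pisier, \cite[Theorem 2.2]{Pis}.) If $F$ is a Lipschitz function of a standard Gaussian vector and $\Phi$ is convex, then $\E\Phi(F-\E F)\le\E\Phi(\frac\pi2|\nabla F|\mathcal N)$, where $\mathcal N$ is an independent standard Gaussian variable.
\item (Chen--Dafnis--Paouris, \cite[Theorem 1]{CDP}.) Let $U_1,\dots,U_m$ be jointly Gaussian centered vectors whose joint covariance matrix is at most $p$ times its block diagonal part, as a quadratic form. Then $\E\prod F_i(U_i)\le\prod\|F_i(U_i)\|_p$ for nonnegative $F_i$.
\end{enumerate}

\subsection{Some properties of the continuum GFF}

Let $h$ be a whole-plane GFF. For a signed measure $\mu$ of total mass zero, $h(\mu)$ has variance
$$\En(\mu)=-\iint\log|z-w|\,\mu(dz)\mu(dw),$$
which is the squared norm dual to $(\frac1{2\pi}\int|\nabla\varphi|^2)^{1/2}$. Let $\bar h(z,w)$ be the average of $h$ over $[z,w]$. We fix the additive constant by $\bar h(0,1)=0$. The uniform probability measure on a segment of length $r$ has energy $\frac32-\log r$, so
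\begin{equation}\label{eq:var}
\var\bar h(z,w)\le C\,\mathsf s(z,w),\qquad\mathsf s(z,w):=1+\big|\log|z-w|\big|+\log(1+|z|+|w|).
\end{equation}

\begin{lemma}\label{lem:energy}
Let $\Gamma_1,\Gamma_2:[0,1]\to\CC$ be continuous with $\sup|\Gamma_1-\Gamma_2|\le\delta\le\frac12$, and let $\nu_1,\nu_2$ be the images of Lebesgue measure. Suppose that $M\ge1$, and that each $\nu_i$ gives a disc of radius $r$ mass at most $M\sqrt r$ for all $r$, and at most $Mr$ for $r\ge\delta^2$. Then $\En(\nu_1-\nu_2)\le CM\delta\log(1/\delta)$.
\end{lemma}

\begin{proof}
At two points within distance $\delta$, the logarithmic potential of $\nu_i$ differs by at most
$$\sup_z\int\log\Big(1+\frac\delta{|z-w|}\Big)\nu_i(dw)=\sup_z\int_0^\infty\frac{\delta\,\nu_i(B(z,r))}{r(r+\delta)}\,dr\le CM\delta\log(1/\delta).$$
Apply this to $\Gamma_1(x),\Gamma_2(x)$ and integrate in $x$.
\end{proof}

In particular, if $|z-z'|,|w-w'|\le\delta|z-w|$ with $\delta\le\frac14$, then
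\begin{equation}\label{eq:cont}
\var\big(\bar h(z,w)-\bar h(z',w')\big)\le C\delta\log(1/\delta).
\end{equation}
When $[z,w]$ is split at $m$ with angle $\phi$, define
$$\Delta=\tfrac12\big(\bar h(z,m)+\bar h(m,w)\big)-\bar h(z,w),\qquad g=\tfrac12\big(\bar h(z,m)-\bar h(m,w)\big).$$
If $\phi=0$, then $\Delta=0$, and $\var g=\log2$ by the parallelogram law. By \eqref{eq:cont}, for $|\phi|\le\frac18$,
\begin{equation}\label{eq:split}
\var\Delta+(\var g-\log2)^2\le C|\phi|\log(1/|\phi|).
\end{equation}

For fixed $K$ let $\mathcal P_K=\{(z,w)\in B(0,K)^2:|z-w|\ge\xi^K\}$. By \eqref{eq:var}, \eqref{eq:cont} and Kolmogorov's criterion, w.o.p.\ $\bar h$ is H\"older continuous on $\mathcal P_K$ with exponent $\frac13$ and constant $\xi^{-C}$. A union bound over a net, whose mesh is a high power of $\xi$, then gives
\begin{equation}\label{eq:unif}
\bar h\prec1,\qquad\Delta\prec|\phi|^{1/2}+\xi
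\end{equation}
uniformly over $(z,w)\in\mathcal P_K$ and splitting points in $B(0,K)$. Also, by the Dudley and Borell--TIS inequalities, w.o.p.
\begin{equation}\label{eq:crudeh}
|\bar h(z,w)|\le Cn\quad\text{for all }z,w\in B(0,2)\text{ with }|z-w|\ge2^{-n}.
\end{equation}

\begin{lemma}\label{lem:decouple}
Let $B_1,\dots,B_m$ be open discs such that no point lies in more than $M$ of the doubled discs $2B_i$. Let $F_i\ge0$ be determined by $h|_{B_i}$ modulo constants. Then $\E\prod F_i\le\prod\|F_i\|_p$ with $p=CM$.
\end{lemma}

\begin{proof}
Let $\mu_i$ be smooth, of mass zero and supported in $B_i$. Let $\varphi$ be a test function with mean $\varphi_i$ on $2B_i$, and let $\psi_i$ be a standard cutoff equal to $1$ on $B_i$ and supported in $2B_i$. The Poincar\'e inequality gives
$$|\mu_i(\varphi)|=|\mu_i(\psi_i(\varphi-\varphi_i))|\le C\En(\mu_i)^{1/2}\|\nabla\varphi\|_{L^2(2B_i)}.$$
By Cauchy--Schwarz and duality, $\En(\sum\mu_i)\le CM\sum\En(\mu_i)$. So (G3) applies when each $F_i$ depends on finitely many variables $h(\mu_i)$. Martingale convergence extends this to bounded $F_i$, and monotone convergence to all $F_i$.
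\end{proof}

\subsection{Some properties of the LQG metric}

The $\hg$-LQG metric $D=D_h$ is a measurable function of $h$ with the following properties \cite{DFGPS,GM,GM2}.
\begin{enumerate}[(M1)]
\item It is a geodesic metric inducing the Euclidean topology. Its internal metric on a deterministic open set $U$ is determined by $h|_U$.
\item Almost surely, for all continuous $\varphi$, the $D_{h+\varphi}$-length of a path is the integral of $e^{\xi\varphi}$ against its $D_h$-length.
\item For $\psi(z)=bz+b'$ with $b\in\CC\setminus\{0\}$, almost surely $D_h(\psi(z),\psi(w))=|b|^{\xi Q}D_{h\circ\psi}(z,w)$ for all $z,w$.
\item $\E D(0,1)^p<\infty$ for $|p|\le2/\xi$.
\end{enumerate}
For (M4), \cite[Theorems 1.10 and 1.11]{DFGPS} give all moments of order $p\in(-\infty,2Q/\xi)$, and $Q>2$. Our normalization of $h$ only changes $D$ by a lognormal factor. Define
$$Y(z,w)=\log D(z,w)-\xi Q\log|z-w|-\xi\bar h(z,w).$$
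It depends only on $h$ modulo constants, and its law does not depend on $(z,w)$. We multiply $D$ by a deterministic constant so that $\E Y(z,w)=0$.

\section{A Gaussian variational problem on polygons}

Consider the centered Gaussian processes
$$X(\alpha)=\sum_{I\in\D_n}|I|\,\bar h(S_I)-\bar h(0,1),\qquad W(\alpha)=\sqrt{2\pi}\int_0^1\!\!\int_0^{f_\alpha(x)}\mathcal W(dy\,dx).$$
For a centered Gaussian process $R$ on $\A_t$ put
$$\M_t(R)=\E\max_{\alpha\in\A_t}\big\{\xi R(\alpha)-\tfrac12\|\alpha\|^2\big\}.$$
The goal of this section is the following comparison.

\begin{proposition}\label{prop:gauss}
We have
\begin{equation}\label{eq:sandwich}
\M_{1/2}(X)-C\xi^{4/3-3\eps}\le\M_1(W)-\tfrac12\xi^2n\log2\le\M_2(X)+C\xi^{4/3-3\eps}.
\end{equation}
Moreover $\M_1(W)=\xi^{4/3}\mathsf m_n$, where $\mathsf m_n$ depends only on $n$ and $\eps$, and $\mathsf m_n/(n\log2)\to(2\pi)^{2/3}a^*$.
\end{proposition}

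Given $\alpha$ and $\beta$, we write throughout this section
$$u=f_\alpha-f_\beta,\quad c_I=|\alpha_I-\beta_I|,\quad\rho=\sum_I|I|^2c_I\log^2c_I,\quad\mathcal H(u)=\frac12\iint_{\R^2}u[x,y]^2\,dx\,dy.$$
Note that $d_W^2(\alpha,\beta)=2\pi\int|u|$.

\subsection{The covariance to second order}

\begin{lemma}\label{lem:cov}
For $\alpha,\beta\in\A_4$ we have $d_X^2(\alpha,\beta)=2\pi\int|u|-\mathcal H(u)+O(\theta^2L^6\rho)$.
\end{lemma}

\begin{proof}
Let $v=P_\alpha-P_\beta$ and $w(x)=\sum_{I\ni x}|I|c_I\log^2c_I$, so that $\int w=\rho$. If $w(x)=0$ then $u(x)=v(x)=0$.

\emph{Step 1: a local frame.} Fix $x$ with $w=w(x)>0$ and put $\ell(r)=1+|\log(r/w)|$. Call a number $\omega$ \emph{$\ell$-flat} if $\omega=e^{i\phi+\psi}$ with real $|\phi|\le C\vartheta\ell$ and $|\psi|\le C\min\{1,\vartheta^2\ell\}$. Then $|\omega-1|\le C\vartheta\ell$ and $|\Re\omega-1|\le C\vartheta^2\ell^2$. Define
$$F(x)=\exp\sum_{I\ni x,\,|I|\ge w}\big(i\alpha_IH_I(x)+\log\sec\alpha_I\big).$$
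Since $c_I\le\min\{8\theta,w/|I|\}$ for $I\ni x$, we have $\sum_{I\ni x,|I|\ge r}c_I\le C\vartheta\ell(r)$. So Lemma~\ref{lem:chord} shows that, for every convex combination $\tilde\alpha$ of $\alpha$ and $\beta$,
\begin{equation}\label{eq:flat}
P_{\tilde\alpha}[x,y]/F(x)\text{ is }\ell(|x-y|)\text{-flat},\qquad|u[x,y]|\le C\vartheta\,\ell(|x-y|).
\end{equation}
For $I\ni x$ let $e_I$ be the endpoint of $I$ on the same half as $x$, and let $r_I=|x-e_I|$. The point $P_\alpha(e_I)$ does not depend on $\alpha_I$, and therefore
$$\partial_{\alpha_I}f_\alpha(x)=r_I,\qquad\partial_{\alpha_I}P_\alpha(x)=ir_I\big(1-iH_I(x)\tan\alpha_I\big)P_\alpha[x,e_I].$$
We also have
$$\sum_{I\ni x}c_Ir_I\ell(r_I)^2\le C\sum_{I\ni x}c_I|I|\ell(|I|)^2\le Cw,$$
because $\ell(|I|)\le2|\log c_I|$ when $|I|\ge w$, and the terms with $|I|<w$ sum to $O(\theta w)$. Put $z(x)=v(x)/(iF(x))$, with $z(x)=0$ when $w(x)=0$. Integrating the derivatives from $\beta$ to $\alpha$ gives
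\begin{equation}\label{eq:z}
|z|\le Cw,\qquad|\Im z|\le C\vartheta w,\qquad|\Re z-u|\le C\vartheta^2w.
\end{equation}

\emph{Step 2: an exact formula.} Let $s=x-y$. Let $\Lambda$ be the square root of $P_\alpha[x,y]P_\beta[x,y]$ with argument $\frac12(f_\alpha+f_\beta)[x,y]+O(\vartheta^2)$, and set
$$\zeta=\frac{v(x)}{is\Lambda},\quad\zeta'=\frac{v(y)}{is\Lambda},\quad q=\frac{z(x)}s,\quad q'=\frac{z(y)}s,\quad\varpi=\zeta-\zeta'=\frac{P_\alpha[x,y]-P_\beta[x,y]}{i\Lambda}.$$
Below, $w$, $z$ and $\ell=\ell(|s|)$ refer to the point $x$. By \eqref{eq:flat} we have $\zeta=q\omega$ with $\omega$ $\ell$-flat, and $|\varpi|\le C\vartheta\ell$. The analogous statements hold at $y$. Direct multiplication gives
\begin{equation}\label{eq:cross}
1+\zeta\zeta'=\frac{P_\alpha(x)-P_\beta(y)}{P_\beta(x)-P_\beta(y)}\cdot\frac{P_\beta(x)-P_\alpha(y)}{P_\alpha(x)-P_\alpha(y)}.
\end{equation}
By the definition of $\En$, this shows that $d_X^2=\iint_{\R^2}\log|1+\zeta\zeta'|$, where the integrand vanishes off $[0,1]^2$. Also $\int_\R\log|1+z^2/s^2|\,ds=2\pi|\Re z|$. In view of \eqref{eq:z}, it suffices to show that the symmetric function
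$$T=\log|1+\zeta\zeta'|-\tfrac12\log|1+q^2|-\tfrac12\log|1+q'^2|+\tfrac12u[x,y]^2$$
satisfies $\iint|T|\le C\vartheta^2L^4\rho$.

\emph{Step 3: exceptional pairs.} Choose a constant $K\ge1$ so that $|q|,|\zeta|\le\frac1{10}$ when $|s|\ge Kw$. Let $\Sigma_x$ be the set of $y$ such that $|s|\le\vartheta^2w$ or $|1+q^2|\le\vartheta L^2$. It is contained in $\{|s|\le Kw\}$, and
\begin{equation}\label{eq:Sigma}
|\Sigma_x|\le C\vartheta^2L^2w,\qquad\int_{y\notin\Sigma_x,\,|s|\le Kw}|1+q^2|^{-2}\,dy\le Cw.
\end{equation}
Indeed, if $|\Im z|\le|z|/2$ then $|1+q^2|\ge1$. Otherwise $|z|\le C\vartheta w$, and both bounds follow from $|1+q^2|\ge\big|1-|z|^2/s^2\big|$.

Since $|v(y)|\le C(w+|s|)$, the three logarithms in $T$ are at most $C\ell$. If we truncate their arguments from below at $\vartheta^4$, then $T$ becomes $O(L+\ell^2)$, and its integral over $\Sigma_x$ is $O(\vartheta^2L^4w)$.

The truncation changes $T$ by $O(\vartheta^2\rho)$ in $L^1(\R^2)$. To see this, fix $x$ and $t\le\frac12$. The set of $y$ with $|1+q^2|\le t$ has measure $O(tw)$. If the first factor in \eqref{eq:cross} has modulus at most $t$, then $|s|\le Cw$ and $|P_\alpha(x)-P_\beta(y)|\le Ctw$. As $P_\beta$ is bi-Lipschitz, this again confines $y$ to a set of measure $O(tw)$. The second factor is similar, and for $q'$ we exchange $x$ and $y$. Integrating these bounds against $dt/t$ over $t\le\vartheta^2$ proves the claim.

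Thus the pairs with $y\in\Sigma_x$ or $x\in\Sigma_y$ contribute $O(\vartheta^2L^4\rho)$.

\emph{Step 4: the remaining pairs.} The identity $(1+\zeta\zeta')^2=(1+\zeta^2)(1+\zeta'^2)-\varpi^2$ gives $2T=T_1+T_1'+T_2$, where
$$T_1=\log\Big|\frac{1+\zeta^2}{1+q^2}\Big|,\qquad T_2=\log\Big|1-\frac{\varpi^2}{(1+\zeta^2)(1+\zeta'^2)}\Big|+u[x,y]^2,$$
and $T_1'$ is $T_1$ with $x$ and $y$ exchanged.

Write $T_1=\log|1+b(\omega^2-1)|$ with $b=z^2/(s^2+z^2)$. For $|s|\le Kw$ we have $\ell\le CL$ and $|b|\le1+|1+q^2|^{-1}\le2/(\vartheta L^2)$. For $|s|>Kw$ we have $|b|\le Cw^2/s^2$ and $|\Im b|\le C\vartheta w^2/s^2$. In both cases $|b(\omega^2-1)|\le\frac12$. Hence $|1+\zeta^2|\ge\frac12|1+q^2|$ and
$$|T_1|\le C\vartheta\ell\,|\Im b|+C\vartheta^2\ell^2(|b|+|b|^2).$$
The function $\Im b$ has constant sign in $s$. It vanishes if $\Re z=0$, and otherwise $\int_\R b\,ds=\pm\pi z$. So $\int|\Im b|\,ds\le\pi|\Im z|\le C\vartheta w$. With \eqref{eq:Sigma} we get $\int_{y\notin\Sigma_x}|T_1|\,dy\le C\vartheta^2L^2w$. The term $T_1'$ is symmetric.

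For $T_2$ we may assume by symmetry that $w(y)\le w(x)$. If $|s|\le Kw$, the fraction in $T_2$ is $O(L^{-2})$, so
$$|T_2|\le C\vartheta^2L^2\big(1+|1+q^2|^{-2}+|1+q'^2|^{-2}\big).$$
The last term in the parentheses is at most $2$ unless $|s|\le Kw(y)$, in which case we integrate it in $x$ first. By \eqref{eq:Sigma} this region contributes $O(\vartheta^2L^2\rho)$.

If $|s|>Kw$, then $T_2=u[x,y]^2-\Re(\varpi^2)+O(|\varpi|^2w^2/s^2)$. Apply \eqref{eq:z} at $x$ and at $y$, and note that $r(1+\log(|s|/r))^j$, for $j=1,2$, is increasing in $r\le|s|$ up to a constant factor. This gives
$$|s\varpi|\le Cw,\qquad|\Im(s\varpi)|\le C\vartheta\ell w,\qquad\Re(s\varpi)=u(x)-u(y)+O(\vartheta^2\ell^2w).$$
Therefore $|T_2|\le C\vartheta^2\ell^2w^2/s^2$, whose integral over $|s|>Kw$ is $O(\vartheta^2w)$.
\end{proof}

\subsection{Stability of the maximum}

\begin{lemma}\label{lem:stability}
Let $t\le2$ and $R=R_0+W/\sqrt2$, where $R_0$ is a centered Gaussian process on $\A_t$ independent of $W$. If a centered Gaussian process $R'$ satisfies $|d_{R'}^2-d_R^2|\le\theta^2L^7\rho$ on $\A_t$, then $\M_t(R')\approx\M_t(R)$.
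\end{lemma}

\begin{proof}
Let $\delta=2^{-l}\in(\theta/2,\theta]$ and $c_0=200\theta\delta$. Write $\rho=\rho_1+\rho_2$, where $\rho_1$ contains the terms with $c_I<c_0$. We pay for $\rho_1$ with an independent noise, and for $\rho_2$ by changing the intensity of $W$.

Let $V_I$ be stationary Gaussian processes on $\R$ with covariance $\exp(-|s-s'|^{1/2})$, independent of each other and of everything else. Put $V(\alpha)=\theta^2L^5\sum_I|I|V_I(\alpha_I/c_0)$. Since $c\log^2c\le CL^2\sqrt{cc_0}$ for $c\le c_0$,
\begin{equation}\label{eq:V}
d_V^2\ge\theta^2L^7\rho_1,\qquad\E\max_{\A_t}V\le Cn\theta^2L^6.
\end{equation}

Let $\mathcal W_1,\mathcal W_2$ be independent white noises on $[0,1]\times(0,\infty)$. For a bounded function $m(x,p)$ define
$$W^m(\alpha)=\sqrt2\iint\frac{m(x,p)}p\Big[\big(\cos(pf_\alpha(x))-1\big)\,d\mathcal W_1+\sin(pf_\alpha(x))\,d\mathcal W_2\Big].$$
This is linear in $m$, and
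$$d_{W^m}^2=4\iint m(x,p)^2\,\frac{1-\cos(pu(x))}{p^2}\,dp\,dx.$$
In particular we may take $W=W^1$. For $j<n$ let $E_j$ be the union of those intervals in $\D_{j+l}$ that have an endpoint in $2^{-j-1}\Z$. Let $m_j$ be the indicator of $E_j\times[2^j/\theta,\,40\cdot2^j/c_0]$, and write $d_j=d_{W^{m_j}}$. We claim that
\begin{equation}\label{eq:two}
\rho_2\le\frac{CL^2}\theta\sum_{j<n}d_j^2,\qquad\E\max_{\A_t}W^{m_j}\le C\theta\sqrt L.
\end{equation}

Let $I\in\D_j$ with $c_I\ge c_0$. The value of $u$ at the midpoint of $I$ differs by $c_I|I|/2$ from the mean of its values at the endpoints. So $|u(x_0)|\ge c_I|I|/4$ at one of these three points. Take $J\in\D_{j+l}$ inside $I$ with endpoint $x_0$. On $J$ the function $u$ is within $4\theta|J|\le c_I|I|/50$ of its linear interpolation. The interpolation has modulus at least $|u(x_0)|/3$ on at least half of $J$. There $|u|\ge y_0:=c_I|I|/20$. The frequency band of $m_j$ contains $[1/y_0,2/y_0]$, and
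$$\int_{1/y_0}^{2/y_0}\frac{1-\cos(py)}{p^2}\,dp\ge cy_0\qquad\text{for }|y|\ge y_0.$$
Hence $J$ contributes at least $c\delta|I|^2c_I$ to $d_j^2$. This proves the first claim.

For the second, note that $|E_j|\le C\theta$ and so
$$d_j^2\le C\theta\min\big\{\theta2^{-j},\ 2^j\theta^{-2}\|u\|_{L^\infty(E_j)}^2\big\}.$$
For $i\ge0$ there are $O(2^j(l+2^i))$ dyadic intervals of level at most $j+l+i$ that meet $E_j$. For each such interval $I$, record $f_\alpha$ at its endpoints to precision $\theta|I|$. Given the record of its parent, there are $O(1)$ possibilities. So there are at most $\exp(C2^j(l+2^i))$ records. Two elements with the same record have $\|u\|_{L^\infty(E_j)}\le C\theta^22^{-j-i}$, and thus $d_j\le C\theta2^{-j/2-i}$. The $d_j$-diameter of $\A_t$ is $O(\theta2^{-j/2})$. Dudley's bound gives $\E\max W^{m_j}\le C\theta\sum_i2^{-i}(l+2^i)^{1/2}$, which proves \eqref{eq:two}.

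Now let $m=\theta L^{10}\sum_jm_j$. Each $p$ lies in $O(L)$ of the bands, so $0\le m\le1$. Put $R^\pm=R_0+W^{1\pm m}/\sqrt2$. Since $(1+m)^2\ge1+m$ and $(1-m)^2\le1-m$, the bounds \eqref{eq:V} and \eqref{eq:two} yield
$$d_{R'}^2\le d_{R^+}^2+d_V^2,\qquad d_{R^-}^2\le d_{R'}^2+d_V^2.$$
Apply (G1) to both, and use $R^\pm=R\pm W^m/\sqrt2$. As $\xi n\le2$, we conclude that
$$|\M_t(R')-\M_t(R)|\le\xi\,\E\max V+\xi\theta L^{10}\sum_{j<n}\E\max W^{m_j}\le C\theta^2L^{11}\le C\xi^{4/3-3\eps}.\qedhere$$
\end{proof}

\subsection{Proof of Proposition~\ref{prop:gauss}}\label{sub:shift}

Let $\tilde h$ be an independent GFF and put
$$Z(\alpha)=\int_0^1\tilde h(x)f_\alpha'(x)\,dx=\sum_I|I|\alpha_IZ_I.$$
Here $Z_I$ is half the difference between the averages of $\tilde h$ over $I_-$ and $I_+$, so $\var Z_I=\log2$. We have $d_Z^2=\En(u'\,dx)=\mathcal H(u)$, since both expressions equal $\frac12\int|p||\hat u(p)|^2dp$. By Lemma~\ref{lem:cov}, $d_{X+Z}^2=d_W^2+O(\theta^2L^6\rho)$. As $W$ is in law a sum of two independent copies of $W/\sqrt2$, Lemma~\ref{lem:stability} gives
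\begin{equation}\label{eq:XZ}
\M_1(X+Z)\approx\M_1(W).
\end{equation}

Next fix $\sigma\in\A_{1/2}$ and let $X^\sigma(\alpha)=X(\sigma+\alpha)$. Let $R(\alpha)=\frac12X(2\alpha)+W(\alpha)/\sqrt2$, with $X$ and $W$ independent. By Lemma~\ref{lem:cov}, on $\A_2$ both $d_{X^\sigma}^2$ and $d_R^2$ equal $2\pi\int|u|-\mathcal H(u)+O(\theta^2L^6\rho)$. Applying Lemma~\ref{lem:stability} for $\sigma$ and for $0$, we get
\begin{equation}\label{eq:shift}
\M_t(X^\sigma)\approx\M_t(R)\approx\M_t(X)\qquad(t\le2),
\end{equation}
with constants independent of $\sigma$.

Now let $\sigma_I=\xi Z_I$ if $I$ is not frozen and $|\xi Z_I|\le\theta/2$, and let $\sigma_I=0$ otherwise. Since $\theta/\xi\ge\xi^{-1/3}$, replacing $\xi Z_I$ by $\sigma_I$ changes $\M_1(X+Z)$ by $O(\xi^2)$, and $\E\|\sigma\|^2\approx\xi^2n\log2$. Completing the square gives
$$\xi X(\alpha)+\sum_I|I|\alpha_I\sigma_I-\tfrac12\|\alpha\|^2=\tfrac12\|\sigma\|^2+\xi X^\sigma(\alpha-\sigma)-\tfrac12\|\alpha-\sigma\|^2.$$
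We have $\A_{1/2}\subset\A_1-\sigma\subset\A_2$. Conditioning on $\tilde h$ and using \eqref{eq:XZ} and \eqref{eq:shift} proves \eqref{eq:sandwich}.

By scaling, $\M_1(W)=\xi^{4/3}\mathsf m_n$. Here $\mathsf m_n$ is the expected maximum of $W(\alpha)-\frac12\|\alpha\|^2$ over all $\alpha$ that vanish on frozen intervals and satisfy $|\alpha_I|\le n^\eps$. Without these constraints the expected maximum is $(2\pi)^{2/3}\E A_n$.

For arbitrary $\alpha$, let $\hat\alpha$ be its coordinatewise projection on the constraint set and put $r(\alpha)=\alpha-\hat\alpha$. The triangle inequality in $L^1$ gives
$$d_W^2(\alpha,\beta)\le d_W^2(\hat\alpha,\hat\beta)+\frac\pi2\sum_I|I|^2|r_I(\alpha)-r_I(\beta)|.$$
Use (G1) on increasing compact sets to replace $W(\alpha)$ by $W(\hat\alpha)+2\sum_I|I|B_I(r_I)$, where the $B_I$ are independent two-sided Brownian motions. The difference $\frac12(\alpha_I^2-\hat\alpha_I^2)$ equals $r_I^2/2$ if $I$ is frozen, and is at least $n^\eps|r_I|$ otherwise. Therefore
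\begin{align*}
0\le(2\pi)^{2/3}\E A_n-\mathsf m_n&\le n\,\E\sup_r\big(2B(r)-n^\eps|r|\big)+n2^{1-k}\,\E\sup_r\big(2B(r)-r^2/2\big)\\
&\le Cn^{1-\eps}.
\end{align*}
Together with \eqref{eq:astar}, this completes the proof.\qed

\section{Multi-scale analysis on geodesics}

In this section we connect the Gaussian problem with the metric.

\begin{proposition}\label{prop:reduce}
For $t\in\{\frac12,2\}$ we have $\M_t(X)\approx n(\lambda+\frac12\xi^2)\log2$.
\end{proposition}

\subsection{The recursion}

Split $[z,w]$ at $m$ with angle $\phi$, and write $Y_-=Y(z,m)$ and $Y_+=Y(m,w)$. The two new segments have equal length, so
$$J:=\log\cosh\Big(\frac12\log\frac{D(z,m)}{D(m,w)}\Big)=\log\cosh\Big(\xi g+\frac{Y_--Y_+}2\Big)\ge0.$$
The logarithm of the triangle inequality $D(z,w)\le D(z,m)+D(m,w)$ reads
\begin{equation}\label{eq:step}
Y(z,w)-\frac{Y_-+Y_+}2\le\lambda\log2+\xi Q\log\sec\phi+\xi\Delta+J.
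\end{equation}
Equality holds when $m$ lies on a geodesic from $z$ to $w$. Every such geodesic meets the bisector, so such a point $m$ exists.

We attach the subscript $I$ to these quantities when the segment is the side $S_I$ of $P_\alpha$. Multiply \eqref{eq:step} by $|I|$ and sum over $\T_n$. The terms with $Y$ and with $\Delta$ telescope, and we get
\begin{equation}\label{eq:sum}
Y(0,1)-\sum_{I\in\D_n}|I|Y_I\le n\lambda\log2+\xi Q\sum_{I\in\T_n}|I|\log\sec\alpha_I+\xi X(\alpha)+\sum_{I\in\T_n}|I|J_I.
\end{equation}

\subsection{Concentration of distances}

Write $Y=Y(0,1)$. Let $\Gamma:[0,1]\to\CC$ be a geodesic from $0$ to $1$ with constant $D$-speed. Let $\nu_0$ be Lebesgue measure on $[0,1]$, and let $\nu$ be its image under $\Gamma$.

\begin{lemma}\label{lem:grad}
Let $G\ge0$ be a random variable with $G^2\ge\xi^2\En(\nu-\nu_0)$. Then $\E\Phi(Y)\le\E\Phi(\frac\pi2G\mathcal N)$ for every even convex $\Phi\ge0$, where $\mathcal N$ is an independent standard Gaussian variable.
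\end{lemma}

\begin{proof}
Expand $h=\sum\mathcal N_ie_i$ modulo constants, in an orthonormal basis of the Dirichlet space consisting of smooth compactly supported functions. By (M2), adding $\varphi$ to $h$ changes $Y$ by at most $2\xi\|\varphi\|_\infty$, and
$$Y(h+\varphi)-Y(h)\le\log\nu(e^{\xi\varphi})-\xi\nu_0(\varphi).$$
So $Y$ is Lipschitz in $(\mathcal N_1,\dots,\mathcal N_m)$ when the other coordinates are fixed. At points of differentiability its partial derivatives are $\xi(\nu-\nu_0)(e_i)$, and by Bessel's inequality the gradient has norm at most $G$. Thus $\E(Y\mid\mathcal N_1,\dots,\mathcal N_m)$ is Lipschitz with gradient bounded by $\E(G\mid\mathcal N_1,\dots,\mathcal N_m)$. Apply (G2) and Jensen's inequality, and let $m\to\infty$ using Fatou's lemma.
\end{proof}

\begin{lemma}\label{lem:holder}
We have $\E e^{2|Y|/\xi}\le C$. Moreover there is a random variable $\Omega\ge3$ such that $\E e^{(\Omega-3)/(2\xi)}\le C$, $\En(\nu-\nu_0)\le C\Omega$, and
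\begin{equation}\label{eq:Omega}
\big|\log D(z,w)-\xi Q\log|z-w|\big|\le\Omega+\mathsf s(z,w)/10\qquad\text{for all }z\ne w.
\end{equation}
\end{lemma}

\begin{proof}
By \eqref{eq:apriori}, $0.9\le\xi Q\le1$. By (M4), $M:=\E e^{2|Y|/\xi}$ is finite. Let $\Xi(z,w)$ be the left side of \eqref{eq:Omega} and let $\mathcal G_m=2^{-m}\Z^2\cap[-2^m,2^m]^2$. For an absolute constant $\kappa\le0.1$ chosen below, put
$$\Omega_0=\sup_{m\ge1}\ \max_{z\ne w\in\mathcal G_m}(\Xi(z,w)-\kappa m)_+.$$
By \eqref{eq:var} and Cauchy--Schwarz, $\E e^{\Xi/\xi}\le M^{1/2}e^{Cm}$ on $\mathcal G_m$. Summing over all pairs and all $m$, we get for small $\xi$ that
\begin{equation}\label{eq:Omega0}
\E e^{\Omega_0/\xi}\le2M^{1/2}.
\end{equation}

Let $z_m$ be a point of $\mathcal G_m$ nearest to $z$. Summing $D(z_j,z_{j+1})$ over $j\ge m$ gives $D(z,z_m)\le Ce^{\Omega_0}2^{-m/2}$ for $|z|\le2^m$. Given $z\ne w$, take $m=\lceil C_1(\Omega_0+\mathsf s(z,w))\rceil$ with $C_1$ large and independent of $\kappa$. Then $D(z,z_m)$ and $D(w,w_m)$ are at most a tenth of $D(z_m,w_m)\ge ce^{-\Omega_0-\kappa m-\mathsf s(z,w)}$. Hence $\Xi(z,w)\le\Omega_0+\kappa m+2$. With $\kappa=1/(10C_1)$ this gives \eqref{eq:Omega} for $\Omega=2\Omega_0+3$.

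By \eqref{eq:Omega}, $|\log D(0,1)|\le C\Omega$, and $D(0,z)\ge e^{-C\Omega}|z|^{1/2}$ for $|z|\ge1$. So $\Gamma$ stays in $B(0,e^{C\Omega})$. There $D(z,w)\le e^{C\Omega}|z-w|^{1/2}$, and hence $|\Gamma(s)-\Gamma(s')|\ge e^{-C\Omega}|s-s'|^2$. It follows that $\En(\nu-\nu_0)\le C\Omega$. Now Lemma~\ref{lem:grad} with $\Phi(y)=\cosh(2y/\xi)$, Jensen's inequality and \eqref{eq:Omega0} give
$$M\le2\,\E e^{C\Omega}\le C\big(\E e^{\Omega_0/\xi}\big)^{C\xi}\le CM^{1/2}.$$
Since $M$ is finite, $M\le C$. The bound on $\Omega$ follows from \eqref{eq:Omega0}.
\end{proof}

In particular $\Omega\le4$ w.o.p. On that event $\Gamma\subset B(0,C)$, and on any fixed disc
\begin{equation}\label{eq:biholder}
c|z-w|^2\le D(z,w)\le C|z-w|^{1/2}.
\end{equation}

\begin{lemma}\label{lem:sharp}
For fixed $K$ we have $Y(z,w)\prec\xi^{4/3}$ uniformly on $\mathcal P_K$. Also $\phi\prec\xi^{2/3}$, uniformly over all splittings of pairs $(z,w)\in\mathcal P_K$ at points of $B(0,K)$ that lie on a geodesic from $z$ to $w$.
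\end{lemma}

\begin{proof}
Suppose that $Y\prec\omega=\xi^b$ with $1\le b\le4/3$. This holds for $b=1$ by Lemma~\ref{lem:holder}. A union bound over a net, together with \eqref{eq:biholder} and the H\"older continuity of $\bar h$, gives $Y(z,w)\prec\omega$ uniformly on each $\mathcal P_K$. For a splitting on a geodesic, \eqref{eq:step} is an equality. Since $\lambda,J\ge0$ and $\log\sec\phi\ge\phi^2/2$, we get from \eqref{eq:unif} that $\phi^2\prec\omega+\xi|\phi|^{1/2}$. Thus, uniformly,
\begin{equation}\label{eq:angle}
\phi\prec\omega^{1/2}.
\end{equation}

Split $[0,1]$ at a point of $\Gamma$, then split each new side at a point of the corresponding subarc, and continue for $k$ rounds. Let $P$ be the resulting polygon. Its vertices lie in $B(0,C)$, and all sides have length at least $2^{-k}$, so \eqref{eq:angle} applies to all its angles. Hence $P(x)-x\prec\omega^{1/2}$ uniformly.

By \eqref{eq:apriori} and \eqref{eq:unif}, the time $\Gamma$ spends between the endpoints of $S_I$ is $|I|e^{\delta_I}$, with $\delta_I\prec\xi$ uniformly over $I\in\D_k$. So the vertex $P(x)$ is visited at a time $s$ with $s-x\prec\xi$. Between consecutive vertices $\Gamma$ moves by $O(2^{-k/2})$, by \eqref{eq:biholder}. Therefore
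$$\sup_s|\Gamma(s)-s|\prec\omega^{1/2}.$$

The mass $\nu(B(z,r))$ is at most the $D$-diameter of $\Gamma\cap B(z,r)$ divided by $D(0,1)$. W.o.p.\ this is at most $C\sqrt r$ for all $r$, by \eqref{eq:biholder}. It is at most $Cr$ for $r\ge\xi^2$, because $D(z,w)\le C|z-w|$ on $\mathcal P_K$ w.o.p., and closer pairs are covered by \eqref{eq:biholder}. Lemma~\ref{lem:energy} now gives $\En(\nu-\nu_0)\prec\omega^{1/2}$.

On the exceptional event we use $\En(\nu-\nu_0)\le C\Omega$, and $\Omega$ has bounded moments. Lemma~\ref{lem:grad} with $\Phi(y)=|y|^p$, for all fixed $p$, then yields $Y\prec\xi\omega^{1/4}$. So $b$ may be replaced by $1+b/4$. The iterates converge to $4/3$, which proves the first claim. The second is \eqref{eq:angle}.
\end{proof}

\subsection{Averaging along polygons}

Let $\tau=\xi^{4/3-\eps}$, and let $E$ be the event that the following hold.
\begin{enumerate}[(a)]
\item The $D$-diameter of $B(0,10)$ is smaller than $D(B(0,10),\partial B(0,50))$.
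\item $|Y(z,w)|\le\tau$ on $\mathcal P_{10}$.
\item If $z,w\in B(0,4)$ and $1\le|z-w|\le2$, then every splitting of $[z,w]$ on a geodesic from $z$ to $w$ has $|\phi|\le\theta/2$.
\item For all such $z,w$, every polygon obtained from $[z,w]$ by $l+1$ rounds of splittings with angles of modulus at most $2\theta$ satisfies $\big|2^{-l}\sum_{I\in\D_l}g_I^2-\log2\big|\le\xi^{1/3-\eps}$.
\end{enumerate}

\begin{lemma}\label{lem:E}
The event $E$ is determined by $h|_{B(0,100)}$ modulo constants, and it holds w.o.p.
\end{lemma}

\begin{proof}
Condition (a) holds for $D$ if and only if it holds for the internal metric of $B(0,100)$. In that case the two metrics have the same distances and geodesics between points of $B(0,10)$. This gives the first claim. Conditions (a), (b) and (c) hold w.o.p.\ by Lemma~\ref{lem:sharp}, \eqref{eq:unif} and \eqref{eq:biholder}.

For (d), the H\"older continuity of $\bar h$ lets us restrict $z,w$ and the angles to a grid whose mesh is a high power of $\xi$. For $0\le i\le l+1$, let $g_I^{(i)}$ be the value of $g_I$ after all angles of level at least $i$ are set to zero. These variables are determined by $h$, modulo constants, in a disc of radius $C2^{-l}$ about the point of $[z,w]$ corresponding to $I$. The doubled discs have bounded overlap.

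Passing from $i$ to $i+1$ moves the vertices by $O(\theta2^{-i})=O(2^{-l-i})$. By \eqref{eq:cont} and \eqref{eq:split},
$$\var g_I^{(i)}\le C,\qquad\var\big(g_I^{(i+1)}-g_I^{(i)}\big)\le\sigma_i^2:=CL2^{-i}.$$
Let $U_I$ be $(g_I^{(i+1)})^2-(g_I^{(i)})^2$ minus its mean. It is a centered product of two Gaussian variables, so $\E e^{sU_I/\sigma_i}\le e^{Cs^2}$ for $|s|\le c$. By Lemma~\ref{lem:decouple} and Markov's inequality,
$$\P\Big(\Big|2^{-l}\sum_{I\in\D_l}U_I\Big|\ge\sigma_iy\Big)\le2\exp\big(-c2^l\min\{y,y^2\}\big).$$
For $y=2^{(i-l)/2}L^2$ this is at most $2\exp(-c2^iL^2)$. The endpoints and the angles of level at most $i$ take at most $\exp(C2^iL)$ values. So w.o.p.\ all these averages are $O(2^{-l/2}L^3)$. The same argument applies to $(g_I^{(0)})^2-\log2$.

Summing over $i$, the average of $g_I^2-\E g_I^2$ is $O(\theta^{1/2}L^4)$. By \eqref{eq:split}, $\E g_I^2=\log2+O((\theta L)^{1/2})$. Since $\theta^{1/2}=O(\xi^{1/3-\eps/2})$, condition (d) follows.
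\end{proof}

Call $y\in2^{-j}\Z^2$ \emph{bad at level $j$} if $E$ fails for the field $h(y+2^{-j}\,\cdot)$. Given $\alpha\in\A_2$, call $I\in\D_j$ \emph{bad} if the point of $2^{-j}\Z^2$ nearest to the initial point of $S_I$ is bad at level $j$, with ties broken by a fixed rule. If $I$ is not bad, then (b), (c) and (d) apply to $S_I$ after rescaling, by (M3).

\begin{lemma}\label{lem:average}
W.o.p.\ the following hold for all $\alpha\in\A_2$. For each $j\le n$ the bad intervals of $\D_j$ have total length at most $n^{-10}$. Furthermore,
$$Y(0,1)\approx0,\qquad\sum_{I\in\D_n}|I|Y_I\approx0,\qquad\sum_{I\in\T_n}|I|J_I\approx\tfrac12\xi^2n\log2.$$
\end{lemma}

\begin{proof}
By a union bound, w.o.p.\ no point of $B(0,4)$ is bad at a level $j\le k$. Let $k<j\le n$ and consider a square containing $C4^k$ points of $2^{-j}\Z^2$. By Lemmas~\ref{lem:decouple} and~\ref{lem:E}, it contains $n^2$ bad points with probability at most $(C4^k\P(E^c)^c)^{n^2}\le e^{-n^2}$. Only $e^{Cn}$ such lattice squares meet $B(0,4)$, so w.o.p.\ none of them contains $n^2$ bad points.

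The $2^k$ descendants in $\D_j$ of an interval of $\D_{j-k}$ are assigned to points of one such square. By Lemma~\ref{lem:chord}, each point is used $O(1)$ times. So the bad proportion is $O(n^22^{-k})$, which proves the first claim.

By \eqref{eq:crudeh} and \eqref{eq:Omega}, w.o.p.\ all $|Y_I|$ and $J_I$ are $O(n)$. Hence bad intervals make a negligible contribution, and the claims about $Y$ follow from (b). By \eqref{eq:unif} and Lemma~\ref{lem:sharp}, the levels $j<l$ contribute $O(\xi^{2-\eps})$ to $\sum|I|J_I$.

Finally let $l\le j<n$, and group the intervals of $\D_j$ by their ancestors $I'\in\D_{j-l}$. If $I'$ is not bad, then each $I$ in its group has $J_I=\log\cosh(\xi g_I+y_I)$ with $|y_I|\le\tau$, and $g_I^2\le2^l$ by (d). Using $\log\cosh x=x^2/2+O(x^4)$, condition (d) and Cauchy--Schwarz, we get
\begin{equation}\label{eq:J}
2^{-l}\sum_{I\in\D_j,\,I\subset I'}J_I=\tfrac12\xi^2\log2+O\big(\xi^{7/3-\eps}+\xi\tau+\xi^42^l\big)=\tfrac12\xi^2\log2+O(\xi^{7/3-\eps}).
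\end{equation}
It remains to multiply by $|I'|$ and sum over $I'$ and over $j<n\le2/\xi$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:reduce}]
Work on the event of Lemma~\ref{lem:average}, intersected with $\{\Omega\le4\}$. By \eqref{eq:apriori}, $\xi Q\log\sec\alpha_I=\alpha_I^2/2+O(\xi\theta^2)$. So for all $\alpha\in\A_2$, the right side of \eqref{eq:sum} minus its left side is
\begin{equation}\label{eq:gap}
n\big(\lambda+\tfrac12\xi^2\big)\log2+\xi X(\alpha)+\tfrac12\|\alpha\|^2+O(\xi^{4/3-3\eps}).
\end{equation}
This difference is always nonnegative. We now construct $\alpha\in\A_{1/2}$ for which it is negligible.

Start from $I=[0,1)$. If the current interval $I$ is frozen or bad, give the angle $0$ to $I$ and to all its descendants. Otherwise split $S_I$ on a geodesic between its endpoints, and continue with $I_-$ and $I_+$. Whether $I$ is bad depends only on angles already chosen, so this is well defined. By (c), $\alpha\in\A_{1/2}$.

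Equality holds in \eqref{eq:step} except at the stopped intervals and their descendants. By Lemma~\ref{lem:average}, their lengths sum to $O(n^{-8})$. At each of them the two sides of \eqref{eq:step} differ by $O(n)$, by \eqref{eq:Omega}. So the difference \eqref{eq:gap} is $O(n^{-7})$ for this $\alpha$. We conclude that w.o.p.
$$\max_{\alpha\in\A_t}\big\{-\xi X(\alpha)-\tfrac12\|\alpha\|^2\big\}\approx n\big(\lambda+\tfrac12\xi^2\big)\log2.$$
Lemma~\ref{lem:energy} gives $\var X(\alpha)\le C\theta L$. By Gaussian concentration, the mean and the median of the maximum differ by $O(\xi\sqrt{\theta L})=O(\xi^{4/3-\eps})$. Since $-X$ has the same law as $X$, the proposition follows.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:lambda}}

Let $\Psi(\xi)=\xi^{-4/3}(\lambda(\xi)+\xi^2)$. Propositions~\ref{prop:gauss} and~\ref{prop:reduce} give $\xi^{4/3}\mathsf m_n\approx n(\lambda+\xi^2)\log2$. That is,
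$$\Psi(\xi)=\frac{\mathsf m_n}{n\log2}+O(\xi^{1-3\eps})\qquad\text{for every integer }n\in[1/(2\xi),2/\xi].$$
In particular $\Psi(\xi)\to(2\pi)^{2/3}a^*$ as $\xi\to0$. The same integer $n=\lceil1/\xi\rceil$ is allowed for both $\xi$ and $\xi/2$, so $\Psi(\xi)-\Psi(\xi/2)=O(\xi^{1-3\eps})$. Summing along $\xi,\xi/2,\xi/4,\dots$ gives
$$\Psi(\xi)=(2\pi)^{2/3}a^*+O(\xi^{1-3\eps}).$$
As $\eps$ is arbitrary, this is \eqref{eq:lambda}.

The definitions give the identity
$$\lambda+\xi^2=\Big(1-\frac2{d_{\hg}}\Big)\Big(1-\frac{\hg^2}{2d_{\hg}}\Big).$$
It first shows that $d_{\hg}=2+O(\hg^{4/3})$. It then gives $d_{\hg}-2=2(\lambda+\xi^2)(1+O(\hg^{4/3}))$, with $\xi=\frac\hg2(1+O(\hg^{4/3}))$. Substituting \eqref{eq:lambda} yields \eqref{eq:dim}.\qed

\subsection{Proof of Theorem~\ref{thm:main}}

Let $\xi=\sqrt{2/\pi}\,\gamma$ and $\chi=\xi Q\ge0.9$. The expansion of $\chi$ is \eqref{eq:lambda}, so it remains to show that $\chi$ governs the expected distance. We use the following result of Ang \cite[Theorem 1.5]{Ang}. Fix a closed square $K$ inside an open square $U$ whose closure lies in $(0,1)^2$. With probability tending to one, any two vertices of $NK$ are joined inside $NU$ by a path of weight at most $N^{\chi+o(1)}$. Also, for fixed distinct $z,w\in(0,1)^2$, the distance between the vertices nearest to $Nz$ and $Nw$ is $N^{\chi+o(1)}$ with probability tending to one. The second statement gives the lower bound on the expectation.

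For the upper bound fix a small $\delta>0$. Call a rectangle \emph{regular} if, for some $r\ge1$, its side lengths lie in $[r,100r]$ and its distance from $\partial V_N$ is at least $r$. We claim that its lightest crossing, in either direction, has expected weight at most $C_{\gamma,\delta}N^{\chi+3\delta}$.

Let $m=\lfloor r^{1-\delta}\rfloor$, and consider the $O(r^{2\delta})$ sites $v\in m\Z^2$ within distance $2m$ of the rectangle. In the box of side $8m$ centered at $v$, write $\eta_N=\eta^v+\varphi^v$, where $\eta^v$ is a GFF with zero boundary values and $\varphi^v$ is harmonic. Call $v$ \emph{open} if any two vertices of the concentric box of side $4m$ are joined, inside the concentric box $B_v$ of side $6m$, by a path of $\eta^v$-weight at most $m^{\chi+\delta}$.

These events have a bounded range of dependence, and their probability tends to one as $m\to\infty$. For large $r$, a Peierls argument gives, with probability at least $1-e^{-cr^\delta}$, an open path of sites that crosses the rectangle within its middle third. This yields a crossing of weight at most
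$$m^{\chi+\delta}\sum_v\max_{B_v}e^{\gamma\varphi^v}.$$
Standard Green's function estimates (see \cite[Section 2]{DG16}) give $\var\varphi^v(v)\le C\log(N/m)$, and $\var(\varphi^v(x)-\varphi^v(y))\le C|x-y|/m$ on $B_v$. By the Dudley and Borell--TIS inequalities,
$$\E\max_{B_v}e^{\gamma\varphi^v}\le C(N/m)^{C\gamma^2}\le C(N/m)^\chi$$
if $\gamma_0$ is small. So the bound on the weight has mean $O(N^{\chi+3\delta})$. If there is no open path, or if $r$ is bounded, we use a straight crossing. By Cauchy--Schwarz this contributes at most $C_{\gamma,\delta}N^{C\gamma^2}$. The claim follows.

Cover $[N/40,39N/40]^2$ by boundedly many regular horizontal strips of width about $N/40$, and likewise by vertical ones. The union $\mathcal C$ of their lightest lengthwise crossings is connected. Let $x\in V_N$; by symmetry we may assume that $x\in[0,N/2]^2$. For $r=1,2,4,\dots$ with $r\le N/10$, take the lightest horizontal crossing of $x+[r,4r]\times[r,2r]$ and the lightest vertical crossing of $x+[2r,4r]\times[r,4r]$. These rectangles are regular, and consecutive crossings meet. The first crossing is within bounded distance of $x$, and the last horizontal one meets $\mathcal C$.

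Thus any two vertices are connected by $O(\log N)$ such crossings and $O(1)$ further vertices. Hence $\max_{x,y}\E D_{N,\gamma}(x,y)\le C_{\gamma,\delta}N^{\chi+3\delta}\log N$. Letting $\delta\to0$ completes the proof.\qed

\begin{thebibliography}{99}
\small
\bibitem{AT} R.~J. Adler and J.~E. Taylor. \emph{Random Fields and Geometry}. Springer, 2007.
\bibitem{Ang} M.~Ang. Comparison of discrete and continuum Liouville first passage percolation. \emph{Electron. Commun. Probab.} 24, 2019.
\bibitem{Cai} C.~Cai. Closed response calculus and joint densities for the Liouville quantum gravity metric. arXiv:2609.27861.
\bibitem{CC} C.~Cardoso-Perell\'o and A.~Contreras-Hip. Improved bounds for the Hausdorff dimension of Liouville quantum gravity. arXiv:2612.08222.
\bibitem{CDP} W.-K. Chen, N.~Dafnis and G.~Paouris. Improved H\"older and reverse H\"older inequalities for Gaussian random vectors. \emph{Adv. Math.} 280, 2015.
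\bibitem{DEP} B.~Dembin, D.~Elboim and R.~Peled. Minimal surfaces in strongly correlated random environments. arXiv:2504.10379.
\bibitem{DDDF} J.~Ding, J.~Dub\'edat, A.~Dunlap and H.~Falconet. Tightness of Liouville first passage percolation for $\gamma\in(0,2)$. \emph{Publ. Math. IH\'ES} 132, 2020.
\bibitem{DG16} J.~Ding and S.~Goswami. Liouville first passage percolation: the weight exponent is strictly less than 1 at high temperatures. arXiv:1605.08392.
\bibitem{DG19} J.~Ding and S.~Goswami. Upper bounds on Liouville first-passage percolation and Watabiki's prediction. \emph{Comm. Pure Appl. Math.} 72, 2019.
\bibitem{DGw} J.~Ding and E.~Gwynne. The fractal dimension of Liouville quantum gravity: universality, monotonicity, and bounds. \emph{Comm. Math. Phys.} 374, 2020.
\bibitem{DW} J.~Ding and M.~Wirth. Correlation length of the two-dimensional random field Ising model via greedy lattice animal. \emph{Duke Math. J.} 172, 2023.
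\bibitem{DFGPS} J.~Dub\'edat, H.~Falconet, E.~Gwynne, J.~Pfeffer and X.~Sun. Weak LQG metrics and Liouville first passage percolation. \emph{Probab. Theory Related Fields} 178, 2020.
\bibitem{GM} E.~Gwynne and J.~Miller. Existence and uniqueness of the Liouville quantum gravity metric for $\gamma\in(0,2)$. \emph{Invent. Math.} 223, 2021.
\bibitem{GM2} E.~Gwynne and J.~Miller. Conformal covariance of the Liouville quantum gravity metric for $\gamma\in(0,2)$. \emph{Ann. Inst. Henri Poincar\'e Probab. Stat.} 57, 2021.
\bibitem{GP} E.~Gwynne and J.~Pfeffer. Bounds for distances and geodesic dimension in Liouville first passage percolation. \emph{Electron. Commun. Probab.} 24, 2019.
\bibitem{LS} T.~Leighton and P.~Shor. Tight bounds for minimax grid matching with applications to the average case analysis of algorithms. \emph{Combinatorica} 9, 1989.
\bibitem{NTV} F.~Nazarov, S.~Treil and A.~Volberg. The $Tb$-theorem on non-homogeneous spaces. \emph{Acta Math.} 190, 2003.
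\bibitem{OP} F.~Otto and M.~Palmieri. Quantitative homogenization of the maximal action of curves in a Brownian potential. arXiv:2604.27519.
\bibitem{OPW} F.~Otto, M.~Palmieri and C.~Wagner. On minimizing curves in a Brownian potential. arXiv:2503.12471.
\bibitem{Pis} G.~Pisier. Probabilistic methods in the geometry of Banach spaces. In \emph{Probability and Analysis}, Lecture Notes in Math. 1206, Springer, 1986.
\bibitem{SVBO} U.~Schulz, J.~Villain, E.~Br\'ezin and H.~Orland. Thermal fluctuations in some random field models. \emph{J. Stat. Phys.} 51, 1988.
\bibitem{Wat} Y.~Watabiki. Analytic study of fractal structure of quantized surface in two-dimensional quantum gravity. \emph{Progr. Theoret. Phys. Suppl.} 114, 1993.
\end{thebibliography}

\end{document}
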